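\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
\numberwithin{equation}{section}

\newcommand{\nC}{\mathbb{C}}
\newcommand{\nP}{\mathbb{P}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sU}{\mathscr{U}}
\newcommand{\sZ}{\mathscr{Z}}
\DeclareMathOperator{\length}{length}

\begin{document}

\title{The triple curve of a smooth threefold in $\nP^5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of De Poi, Mezzetti and Sierra that the Palatini scroll is the only smooth threefold in $\nP^5$ whose general projection to $\nP^4$ has a reducible triple curve. This is the analogue for threefolds of Franchetta's characterization of the Veronese surface.
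\end{abstract}

\maketitle

\section{Introduction}

\noindent All varieties in this paper are defined over $\nC$. Let $X\subset\nP^5$ be a smooth irreducible threefold and let $p\in\nP^5$ be a general point. A line is $k$-secant to $X$ if it meets $X$ in a finite scheme of length at least $k$. The points of $X$ lying on trisecant lines through $p$ form a curve, possibly empty, called the {\em triple curve} of $X$. It is the locus of triple points of the projection $X\to\nP^4$ from $p$.

Our purpose is to determine when this curve is reducible.

\begin{theorem}\label{main}
Let $X\subset\nP^5$ be a smooth irreducible threefold. If the triple curve of $X$ is reducible, then $X$ is a Palatini scroll.
\end{theorem}

\noindent The Palatini scroll has degree $7$ and is ruled by lines over a cubic surface. Its triple curve is known to be reducible. The corresponding statement for surfaces is a classical theorem of Franchetta \cite{Fra}: the double curve of a general projection of a smooth surface in $\nP^4$ is reducible only for the projected Veronese surface. Theorem \ref{main} was conjectured by De Poi, Mezzetti and Sierra \cite[Conjecture 1]{DMS}, who showed that it implies the conjecture of Peskine and Van de Ven on the quadratic normality of smooth threefolds in $\nP^5$. The local structure of the multiple loci of a general projection was determined by Gruson and Peskine \cite{GP13}, and we use their theorem throughout.

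The triple curve could be reducible for two reasons. The trisecant lines could form several families, or the lines of one family through $p$ could form several curves. We treat both by studying the surface of trisecant lines through a general point $x$ of $X$. The main difficulty is that this surface need not be normal. We show that its singular curves lie in at most three hyperplanes, which are tangent to it along them. A degree count then shows that the three triples containing $x$ on a general $4$-secant line belong to one component of the surface (Proposition \ref{same}). This excludes the first possibility. In the second case the components of the triple curve define a finite cover of $\nP^5$; a related cover is constructed in \cite{DMS} from a section of $\sO_X(2)$. Letting $p$ tend to $x$ on a suitable sheet, we obtain a lower bound for the sectional genus of $X$, which is compatible with Halphen's bound only in degree at most $9$.

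\section{Multisecant lines through a general point of $\nP^5$}

\noindent From now on $X\subset\nP^5$ is a smooth irreducible threefold with nonempty triple curve. Then $X$ lies on no quadric, since such a quadric would contain every trisecant line. We write $H$ for the hyperplane class, $K$ for the canonical class, $N$ for the normal bundle, $d$ for the degree, $\pi$ for the sectional genus and $S$ for a general hyperplane section. We begin with the known results that we need.

\begin{theorem}\label{known}
\begin{itemize}
\item[(1)] One has $H^1(\sO_X)=0$, and $X$ and $S$ are linearly normal. Hence a general curve section of $X$ lies on no quadric.
\item[(2)] A hyperplane is tangent to $X$ along a set of dimension at most one. The Gauss map of $X$ is finite and birational onto its image.
\item[(3)] If $d\le 6$ or if $K+2H$ is not big, then $X$ is a Bordiga scroll, a Palatini scroll or a scroll over a K3 surface. The invariants $(d,\pi,\chi(\sO_S))$ are $(6,3,1)$, $(7,4,1)$ and $(9,8,2)$ respectively.
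\end{itemize}
\end{theorem}

\begin{proof}
Statements (1) and (2) follow from the theorems of Barth \cite{Bar} and Zak \cite{Zak}. For (3) see \cite{Ion} when $d\le6$, and \cite{Ott} and \cite[Theorems 3.2, 3.3, 5.3 and Proposition 5.2]{DP} when $K+2H$ is not big. The other threefolds in these lists lie on quadrics.
\end{proof}

\begin{definition}
Let $\sH_k$ be the scheme of pairs $(\ell,Z)$, where $\ell\not\subset X$ is a line and $Z\subset X\cap\ell$ is a subscheme of length $k$. A component of $\sH_k$ is {\em filling} if its lines cover a dense subset of $\nP^5$. For $p\notin X$, let $\Sigma=\Sigma(p)\subset\sH_3$ be the subscheme where $p\in\ell$. Let $D_k=D_k(p)$ be the scheme of tuples $(\ell,x_1,\dots,x_k)$ such that $p\in\ell$ and the divisor $x_1+\dots+x_k$ of $\ell$ is contained in $X$. Thus $D_0=\nP^4$ and $D_1=X$.
\end{definition}

\begin{theorem}[\cite{GP13}]\label{GP}
For general $p$, the scheme $\Sigma$ is a smooth curve and $D_k$ is empty or smooth of pure dimension $4-k$. The locus in $D_k$ where two of the $x_i$ coincide has dimension at most $3-k$.
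\end{theorem}

In particular there are finitely many $4$-secant lines through $p$, and each meets $X$ in exactly four reduced points. The projection identifies $\nP^5\setminus\{p\}$ with the total space of $\sO_{\nP^4}(1)$. So on $D_k$ the difference $x_i-x_j$ is a section of the ample class $H$ pulled back from $\nP^4$.

\begin{lemma}\label{components}
The irreducible components of $D_3$, of $\Sigma$ and of the triple curve correspond bijectively to each other. The surface $D_2$ is connected.
\end{lemma}

\begin{proof}
Every component of $D_2$ or $D_3$ contains a zero of each $x_i-x_j$. The components are disjoint, so each of them is stable under the symmetric group. Since $\dim D_{k+1}<\dim D_k$, distinct components have distinct images in $\nP^4$. This proves the first statement. A general hyperplane section of the image of $D_2$ is the double curve of a general projection of $S$. It is irreducible by Franchetta's theorem, because $S$ is linearly normal.
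\end{proof}

\begin{proposition}\label{mixed}
Suppose that $\Sigma$ is a disjoint union of two nonempty curves $\Sigma_1$ and $\Sigma_2$.
\begin{itemize}
\item[(1)] If $d\ge7$, then some $4$-secant line through $p$ carries both a triple of $\Sigma_1$ and a triple of $\Sigma_2$.
\item[(2)] $X$ is neither a Bordiga scroll nor a scroll over a K3 surface.
\end{itemize}
\end{proposition}

\begin{proof}
Put $n_j=x_j^*c_1(N)$ on $D_k$. In the total space of $\sO_{\nP^4}(1)^{\oplus k}$, the scheme $D_k$ is defined by divided differences of local equations of $X$. Its normal bundle is filtered with quotients $x_j^*N(-(j-1)H)$, so
$$K_{D_k}=n_1+\dots+n_k-(5+k^2)H.$$
The double point scheme of $D_k\to D_{k-1}$ is $D_{k+1}$. Iterating the double point formula \cite[Theorem 9.3]{Ful}, as in \cite{Kle}, we find that the image cycle of $D_{k+1}$ in $D_k$ has class
\begin{equation}\label{class}
(d+k^2)H-n_1-\dots-n_k.
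\end{equation}

Let $\delta_i$ be the degree of $\Sigma_i$ in $\nP^4$, and let $\nu_i$ be the number of its points whose line is $4$-secant. Let $C_i$ be the preimage of $\Sigma_i$ in $D_3$, and let $B_i$ be the image of $C_i$ in $D_2$. Then $H\cdot C_i=6\delta_i$, and $n_j\cdot C_i$ does not depend on $j$. Formula (\ref{class}) for $k=3$ gives $6\nu_i=6(d+9)\delta_i-3n_1\cdot C_i$. The same formula for $k=2$ then gives
\begin{equation}\label{square}
(B_1+B_2)\cdot B_i=2(d-6)\delta_i+4\nu_i.
\end{equation}
Moreover $B_1\cdot B_2$ is the number of points of the reduced scheme $D_4$ with $x_1+x_2+x_3\in\Sigma_1$ and $x_1+x_2+x_4\in\Sigma_2$. If this number were zero and $d\ge7$, then $B_1$ and $B_2$ would be orthogonal classes of positive square on the connected surface $D_2$. This contradicts the Hodge index theorem, and (1) follows.

The triple point formula for $S$ (see \cite{LeB}) reads
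$$\delta_1+\delta_2=\binom{d-1}{3}-\pi(d-3)+2\chi(\sO_S)-2.$$
For a Bordiga scroll the right side is $1$, which is absurd. For a scroll over a K3 surface it is $10$, and there is exactly one $4$-secant line through $p$ by \cite{DeP}. Thus $\nu_1+\nu_2=4$ and $B_1\cdot B_2=2\nu_1\nu_2\le8$. By (\ref{square}) we have $B_i^2=6\delta_i+2\nu_i(\nu_i-2)\ge6\delta_i-2$. So $B_1^2B_2^2\ge4\cdot52>(B_1\cdot B_2)^2$, again against the Hodge index theorem.
\end{proof}

We close this section by recalling how a general multisecant line deforms. Let $\widetilde{\nP}\to\nP^5$ be the blow-up along $X$. Denote by $E$ its exceptional divisor and by $E_x\cong\nP^1$ the fiber over $x\in X$.

\begin{definition}
A pair $(\ell,Z)\in\sH_k$ is {\em free} if $Z$ consists of distinct points $x_1,\dots,x_k$ at which $\ell$ is not tangent to $X$, and the $k$ hyperplanes $\langle\ell,T_{x_i}X\rangle$ are linearly independent.
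\end{definition}

The independence means that $D_k(p)$ is smooth of dimension $4-k$ at this point, for $p\in\ell\setminus X$. So by Theorem \ref{GP} a general point of each component of $\Sigma$ is free. So are the $4$-secant lines through a general point, and the triples on them.

\begin{lemma}\label{free}
Let $(\ell,Z)\in\sH_k$ be free. Then $\sH_k$ is smooth of dimension $8-k$ at this point. The map from the universal line over $\sH_k$ to $\nP^5$ is a submersion at each point of $\ell\setminus Z$. Near each point of $Z$ it lifts to a submersion to $\widetilde{\nP}$.
\end{lemma}

\begin{proof}
Split $N_{\ell/\nP^5}=\sO_\ell(1)^{\oplus4}$ so that the first $k$ coordinates are given by the hyperplanes $\langle\ell,T_{x_i}X\rangle$. The tangent space of $\sH_k$ is $H^0(N')$, where
$$N'=\bigoplus_{i=1}^k\sO_\ell(1)(-x_i)\oplus\sO_\ell(1)^{\oplus(4-k)}.$$
It has the expected dimension $8-k$. The bundle $N'$ is globally generated. It equals $N_{\ell/\nP^5}$ away from $Z$, and near $Z$ it is the normal bundle of the strict transform of $\ell$.
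\end{proof}

In particular, the strict transform of a general line of a filling component meets $E$ at general points of $E$.

\section{Trisecant lines through a general point of the threefold}

\noindent In view of Theorem \ref{known}(3) and Proposition \ref{mixed}(2), we may impose the following condition. It remains in force until the proof of Theorem \ref{main}.

\begin{condition}\label{big}
The divisor $K+2H$ is big. In particular $d\ge7$.
\end{condition}

A general member $C$ of a family of curves covering $X$ then satisfies $(K+2H)\cdot C>0$. Hence no line of $X$ passes through a general point $x\in X$. By biduality the dual variety is a hypersurface, so the second fundamental form of $X$ at $x$ contains a smooth conic. This form is a pencil, because $x_1-x_2$ has a zero on $D_2$ and so the tangent lines of $X$ fill $\nP^5$. We obtain two facts.
\begin{itemize}
\item[(a)] The lines having contact of order at least $3$ with $X$ at $x$ form a finite scheme of length $4$.
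\item[(b)] At most three hyperplanes $\varphi\supset T_xX$ are such that $\varphi|_X$ has degenerate Hessian at $x$. We call them the {\em parabolic hyperplanes} at $x$.
\end{itemize}

We use the same letter for a hyperplane and for its equation. The {\em contact scheme} $C_\varphi$ of a hyperplane $\varphi$ is the singular scheme of $X\cap\varphi$. Let $\sH^\bullet$ be the universal subscheme over $\sH_3$, whose points are the triples $(\ell,Z,x)$ with $x\in Z$. Both $\sH_3$ and $\sH^\bullet$ are locally defined by $6$ equations in a smooth variety of dimension $11$.

\begin{lemma}\label{tangent}
Let $(\ell,Z)\in\sH_3$, and let $c$ be the dimension of the space of linear forms $\varphi$ with $Z\subset C_\varphi$. Then the Zariski tangent spaces of $\sH_3$ at $(\ell,Z)$ and of $\sH^\bullet$ at $(\ell,Z,x)$ have dimension at most $5+c$.
\end{lemma}

\begin{proof}
Let $V$ be the vector space underlying $\nP^5$. Moving $(\ell,Z)$ by projective transformations, we see that it suffices to bound by $c$ the corank of
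$$V\otimes H^0(\sO_\ell(1))\longrightarrow V\otimes H^0(\sO_Z(1))\longrightarrow H^0(N|_Z).$$
The subspace $H^0(\sO_\ell(1))\subset H^0(\sO_Z(1))$ is the kernel of a functional $\tau$. It contains no nonzero $\sO_Z$-submodule, since a nonzero linear form on $\ell$ does not vanish on a scheme of length $2$. A functional on the cokernel therefore has the form $\varphi\otimes\tau$, where $\varphi\in V^*$ kills the restriction to $Z$ of the affine tangent bundle of $X$. The last condition says that $Z\subset C_\varphi$.
\end{proof}

\begin{lemma}\label{tritangent}
Let $W$ be an irreducible variety of triples $(\ell,Z,\varphi)$ with $(\ell,Z)\in\sH_3$ and $Z\subset C_\varphi$. Then $\dim W\le4$. If equality holds, then the hyperplanes $\varphi$ form a surface $\Phi$ in the dual space, and for a general point of $W$ the line $\ell$ is a general line of the plane $\Pi_\varphi=(T_\varphi\Phi)^\perp$.
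\end{lemma}

\begin{proof}
Let $\Phi$ be the closure of the image of $W$, and put $a=\dim\Phi$. For general $\varphi$ the linear space $\Pi_\varphi=(T_\varphi\Phi)^\perp$ has dimension $4-a$. We claim that $\ell\subset\Pi_\varphi$ at a general point of $W$.

Let $\dot\varphi$ be the derivative of $\varphi$ along a tangent vector of $W$. Differentiating $\varphi(z)=0$ for $z\in Z$ gives $\dot\varphi(z)=0$. This suffices unless $Z$ is supported at a single point $z$. In that case the direction $v$ of $\ell$ lies in the kernel of the Hessian of $\varphi|_X$ at $z$. Differentiating $d(\varphi|_X)_z=0$ and evaluating on $v$ gives $d\dot\varphi(v)=0$. The claim follows.

Suppose that $\dim W\ge4$. Each $\ell$ carries finitely many $Z$, so for general $\varphi$ we have a family of lines in $\Pi_\varphi$ of dimension at least $4-a$. This forces $a\le2$. Since $\dim C_\varphi\le1$, a family of dimension at least $3$ must consist of lines in $T_zX$ through $z$, with $z$ moving on a curve and with arbitrary direction. Such a family has dimension exactly $3$. Thus $a\le1$ would give $a=1$ and $T_zX=\Pi_\varphi$ along a curve, contradicting the finiteness of the Gauss map. So $a=2$, and the lemma follows.
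\end{proof}

For a general point $x\in X$, let $T=T(x)$ be the fiber of $\sH^\bullet\to X$ over $x$. It is projective, because no line through $x$ lies in $X$. We denote by $h$ the pullback of the hyperplane class from the space $\nP^4$ of lines through $x$. A hyperplane through $x$ defines a section of $h$.

\begin{proposition}\label{surface}
\begin{itemize}
\item[(1)] $T$ is reduced of pure dimension $2$, and is locally a hypersurface in a smooth threefold.
\item[(2)] At a general point of any curve in its singular locus, $T$ has two smooth transversal branches. One of the parabolic hyperplanes at $x$ vanishes to order at least $2$ along this curve on each branch.
\item[(3)] Every component of $\sH_3$ that meets $T$ is filling.
\end{itemize}
\end{proposition}

\begin{proof}
(1) By Lemmas \ref{tangent} and \ref{tritangent}, $\sH^\bullet$ is a local complete intersection of pure dimension $5$, smooth outside a subset of dimension at most $4$. By generic smoothness, $T$ is a generically smooth local complete intersection of dimension $2$, and so it is reduced. At a point of $T$ we have $c\le1$ in Lemma \ref{tangent}. Otherwise $Z$ would lie in the fiber of the Gauss map through $x$, which is a reduced point. Since $x$ is general, the Zariski tangent space of $\sH^\bullet$ surjects onto that of $X$ at every point of $T$. Hence $T$ has embedding dimension at most $3$ everywhere.

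(2) A general point of a singular curve of $T$ comes from a general point $(\ell,Z,\varphi)$ of a four-dimensional variety $W$ as in Lemma \ref{tritangent}, whose schemes $Z$ sweep out $X$. Put $\Pi=\Pi_\varphi$. The points of $Z$ are general points of one-dimensional components of $C_\varphi\cap\Pi$.

Each such component $C$ sweeps out $X$ as $\varphi$ varies. Indeed, the pairs $(\varphi,z)$ with $z\in C$ form a threefold, while only a pencil of hyperplanes is tangent at each point. If the curves $C$ did not cover $X$, they would cover a surface, and $\Phi$ would contain the whole pencil at a general point of this surface. As the Gauss map is finite, $\Phi$ would contain a two-dimensional family of lines. It would then be a plane, so $\Pi$ would be fixed, which is absurd.

Let $u_1,u_2$ be local coordinates on $\Phi$. Put $y_a=\partial\varphi/\partial u_a$, so that $\Pi=\{\varphi=y_1=y_2=0\}$. Let $A$ be the symmetric $2\times2$ matrix of linear forms $\partial^2\varphi/\partial u_a\partial u_b$. We work in an affine chart of $\nP^5$. Let $z$ be a general point of $C$, move it with $u$, and put $w_a=\partial z/\partial u_a$. Then $w_1$, $w_2$ and the tangent of $C$ span the tangent space of $X$ at $z$. Let $Q$ be the Hessian of $\varphi|_X$ at $z$. Differentiating the identities $y_a(z)=0$ and $d(\varphi|_X)_z=0$ gives
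\begin{equation}\label{hessian}
A_{ab}(z)=-dy_a(w_b)=Q(w_a,w_b).
\end{equation}

The matrix $A(z)$ is invertible. If not, $dy_1$ and $dy_2$ are dependent on $X$ at $z$, so $\Pi$ is tangent to $X$ all along $C$. On the normalization of $C$, the line bundle $T_X/T_\Pi$ then has a nonzero section coming from the deformations of $C$. This gives $-K\cdot C\ge3H\cdot C$, contrary to Condition \ref{big}. By (\ref{hessian}), the functions $y_1,y_2$ are therefore part of a coordinate system on $X$ at $z$, they define $C$, and
$$\varphi|_X\equiv\tfrac12\,y^{t}A^{-1}y \pmod{(y_1,y_2)^3}.$$
In particular $C_\varphi$ is reduced at $z$. So $Z$ consists of three distinct points $x,x_2,x_3$, at which $\ell$ is not tangent to $X$.

Choose affine coordinates $(t,s,y_1,y_2,\varphi)$ centered at $x$ in which $\ell$ is the $t$-axis, and let $x_i$ be the point $t=t_i$. The nearby lines through $x$ are given by $s=\kappa t$, $y=\eta t$, $\varphi=\theta t$, where $\eta=(\eta_1,\eta_2)$. Those which meet $X$ near $x_i$ form a smooth hypersurface $\theta=G_i(\kappa,\eta)$ with $G_i\in(\eta_1,\eta_2)^2$. The quadratic part of $G_i$ at $\kappa=0$ is $\frac12t_i\,\eta^{t}A(t_i)^{-1}\eta$. Thus $T$ is locally the hypersurface $G_2=G_3$ in the coordinates $(\kappa,\eta)$. Since $A(t)$ is affine linear in $t$, the matrix
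$$t_2A(t_2)^{-1}-t_3A(t_3)^{-1}=(t_2-t_3)\,A(t_2)^{-1}A(0)A(t_3)^{-1}$$
is invertible. So $T$ has normal crossings along $\eta=0$, and $\theta$ vanishes there to order at least $2$. Finally $\varphi$ is parabolic at $x$, because it is tangent to $X$ along a curve through $x$.

(3) As $x$ is general, the lines of such a component sweep out a variety $M\supset X$, and they form a family of dimension $5$. Suppose that $M\neq\nP^5$. By a theorem of B.~Segre (see \cite{Rog}), $M$ is a hyperplane, a quadric hypersurface, or a one-parameter union of three-dimensional linear spaces. The first two cases are impossible. In the third, $X$ is covered by surfaces $F$ each lying in a $\nP^3$. Since $H^1(\sO_X)=0$, there are independent sections $a_0,a_1$ of $\sO_X(F)$. There are also independent sections $b_0,b_1$ of $\sO_X(H-F)$. By linear normality $\det(a_ib_j)$ is then a nonzero quadric containing $X$, a contradiction.
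\end{proof}

The next result is the main point of this section.

\begin{proposition}\label{same}
Let $\ell$ be a $4$-secant line through a general point of $\nP^5$, and let $x\in X\cap\ell$. Then the three triples in $X\cap\ell$ which contain $x$ belong to the same irreducible component of $T(x)$.
\end{proposition}

\begin{proof}
By Lemma \ref{free}, $x$ is a general point of $X$, and $\ell$ lies in no parabolic hyperplane at $x$. Moreover $\ell$ moves in a one-dimensional family of $4$-secant lines through $x$. Order the other three points, and then complete and normalize the family. We get a smooth irreducible projective curve $C$ parametrizing tuples $(\ell,x,x_2,x_3,x_4)$.

Let $R_{jk}$ be the divisor on $C$ where $x_j=x_k$. Its class is $x_j^*H+x_k^*H-h$. In the same way $x_j^*H-h$ is the class of the effective divisor where $x_j=x$. Hence
\begin{equation}\label{collide}
\deg R_{jk}\ge h\cdot C>0.
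\end{equation}

For $j=2,3,4$, let $\tau_j\colon C\to T$ be the map which omits $x_j$. Its image meets the smooth locus of $T$, so it lies in a unique component. Suppose that these three components are not all equal. After renumbering, the component $T'$ containing $\tau_4(C)$ contains neither $\tau_2(C)$ nor $\tau_3(C)$. Let $T''$ be the union of the other components of $T$. By Proposition \ref{surface}(1), the scheme $\Delta=T'\cap T''$ is a Cartier divisor on $T'$. We estimate the degree of $\tau_4^*\Delta$ in two ways.

By Proposition \ref{surface}(2), the product of the parabolic hyperplanes at $x$ vanishes on $2\Delta$ after pullback to the normalization of $T'$. This product has at most three factors and does not vanish identically on $C$. Therefore
\begin{equation}\label{upper}
2\deg\tau_4^*\Delta\le3\,h\cdot C.
\end{equation}

On the other hand we claim that
\begin{equation}\label{lower}
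\tau_4^*\Delta\ge R_{24}+R_{34}.
\end{equation}
Let $c\in C$. Extend a local equation of $T''$ at $\tau_4(c)$ to a function $G$ on the smooth space of pairs consisting of a line through $x$ and a divisor of degree $2$ on it. Along $C$, write $G=G(z,z')$ in terms of a coordinate on the lines, and let $z_j$ be the coordinate of $x_j$. Then $G(z_2,z_3)$ is a local equation of $\tau_4^*\Delta$.

If $x_3=x_4\ne x_2$ at $c$, then $G(z_2,z_4)=0$ near $c$, so $z_3-z_4$ divides $G(z_2,z_3)$. The case $x_2=x_4\ne x_3$ is the same. Suppose that $x_2=x_3=x_4$ at $c$. Then $G$ is symmetric, and $G(z_4,z_2)=G(z_4,z_3)=0$. Write $G(a,b)-G(a,b')=(b-b')G'(a;b,b')$. We get $G'(z_4;z_3,z_2)=0$, and hence
$$G(z_2,z_3)=(z_3-z_4)\bigl(G'(z_2;z_3,z_4)-G'(z_4;z_3,z_2)\bigr).$$
The second factor is divisible by $z_2-z_4$. This proves (\ref{lower}).

Now (\ref{collide}), (\ref{upper}) and (\ref{lower}) give $4\,h\cdot C\le3\,h\cdot C$, a contradiction.
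\end{proof}

We shall also need one intersection number on $T$. Let $\sZ$ be the universal divisor of degree $3$ on the universal line over $T$. Let $L$ be the restriction of $\sO(-\sZ)$ to the constant section $x$. Two local equations of $X$ at $x$ give two sections of $L$. They vanish simultaneously at $(\ell,Z)$ exactly when the number
$$\varepsilon(\ell,Z)=\length_x(X\cap\ell)-\length_x(Z)$$
is positive.

\begin{lemma}\label{Lsquare}
On $T$ one has $2L^2=(d-5)(d-6)+8-2\pi$.
\end{lemma}

\begin{proof}
Let $D\to T$ be the flat double cover on which $Z=x+x_2+x_3$ is ordered. Let $R_j$ be the divisor $x_j=x$. The constant section has normal bundle $-h$, so $L=h-R_2-R_3$ on $D$.

Let $X'$ be the blow-up of $X$ at $x$, with exceptional plane $P$. Then $D$ is the double point scheme of the projection $X'\to\nP^4$, and $R_j=x_j^*P$. The double point formula gives $x_{j*}[D]=(d-6)h-K_{X'}$. On $X'$ we have $h^3=d-1$ and $(K_{X'}+2h)h^2=2\pi-2$. The classes $h$, $P$ and $K_{X'}$ have degrees $1$, $-1$ and $-2$ on $P$. So on $D$ we find
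$$h^2=(d-2)(d-3)-2\pi,\qquad h\cdot R_j=d-4,\qquad R_j^2=4-d.$$
Finally $R_2\cap R_3$ is the scheme in (a), and $D$ is Cohen--Macaulay, so $R_2\cdot R_3=4$. Expanding $(h-R_2-R_3)^2$ gives the formula.
\end{proof}

\section{Irreducibility of the triple curve}

\noindent In this section we assume that Condition \ref{big} holds and that $\Sigma$ has $m\ge2$ components. By Proposition \ref{mixed}(1), there is then a $4$-secant line through a general point of $\nP^5$.

\begin{lemma}\label{unique}
The scheme $\sH_3$ has a unique filling component, and its preimage in $\sH^\bullet$ is irreducible.
\end{lemma}

\begin{proof}
Otherwise the filling components would decompose $\Sigma$. By Proposition \ref{mixed}(1), some $4$-secant line through $p$ would carry two triples from different components. These triples are smooth points of $\sH_3$ and have a point of $X$ in common, which contradicts Proposition \ref{same}. The second statement follows from Lemma \ref{components}.
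\end{proof}

Let $\sH$ be the part of this component where $\sH_3$ is smooth, and let $\sU\to\sH$ be the universal line. The general fiber of $\sU\to\nP^5$ is $\Sigma$. So the algebraic closure of $\nC(\nP^5)$ in $\nC(\sU)$ is an extension of degree $m$. Let
$$f\colon Y\longrightarrow\nP^5,\qquad \widetilde f\colon\widetilde Y\longrightarrow\widetilde{\nP}$$
be the normalizations of $\nP^5$ and $\widetilde{\nP}$ in this field. The map $\sU\to\nP^5$ factors through $Y$, so each $(\ell,Z)\in\sH$ determines a lift $\widehat\ell\subset Y$ of $\ell$.

A finite surjective map from a normal variety to a smooth one is \'etale at any point through which it has a local analytic section. Hence Lemma \ref{free} shows that, for a free pair $(\ell,Z)$, the map $f$ is \'etale at the points of $\widehat\ell$ over $\ell\setminus Z$. For $x\in Z$, let $e(\ell,Z,x)\in\widetilde Y$ be the point over $x$ on the strict transform of $\widehat\ell$. By the same lemma, $e$ is a morphism on the free locus of $\sH^\bullet$, and $\widetilde f$ is \'etale along its image.

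Let $x$ be general and let $T_0$ be a component of $T(x)$. By Proposition \ref{surface}(3), a general point of $T_0$ is free. The closure $\Gamma$ of $e(T_0)$ is an irreducible curve mapping onto $E_x$. By Lemma \ref{unique}, the degree of $\Gamma\to E_x$ does not depend on $x$ or on $T_0$.

\begin{lemma}\label{degree}
The map $\Gamma\to E_x$ has degree at least $3$.
\end{lemma}

\begin{proof}
We first show that $f$ is never \'etale at a point of $\widehat\ell$ over $Z$. Otherwise, by the irreducibility in Lemma \ref{unique}, it would be \'etale at all three such points for a general $(\ell,Z)$, and hence all along $\widehat\ell$. It would then map an analytic neighborhood of $\widehat\ell$ isomorphically onto a neighborhood of $\ell$, and every line near $\ell$ would lift to $Y$. But the preimage of a general line is irreducible of degree $m\ge2$, by Bertini's theorem.

Now let $\ell$ be a $4$-secant line through a general point, with $X\cap\ell=\{x_1,\dots,x_4\}$. Let $\widehat\ell_j$ be the lift determined by the triple $Z_j$ which omits $x_j$. Along $\widehat\ell_j$, the map $f$ is \'etale over $x_j$ and is not \'etale over the other three points. So the four lifts are distinct. The three points $e(\ell,Z_j,x_1)$, $j=2,3,4$, lie over the same point of $E_{x_1}$. They are distinct, because $\widetilde f$ is \'etale at them and the lifts are distinct. By Proposition \ref{same}, they lie on the same curve $\Gamma$.
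\end{proof}

\begin{proposition}\label{genus}
One has $\pi\ge\frac12(d-5)(d-6)+4$.
\end{proposition}

\begin{proof}
By Lemma \ref{Lsquare}, it is enough to show that $L^2\le0$ on each component $T_0$ of $T(x)$. Let $(\ell_0,Z_0)$ be a very general point of $T_0$. We shall find a curve through this point on which $L$ has degree zero. Such a curve has nonnegative self-intersection on a resolution of $T_0$, so the Hodge index theorem will finish the proof.

Put $e_0=e(\ell_0,Z_0,x)\in\Gamma$. A general point $p\in\ell_0$ is a general point of $\nP^5$. Let $F_p$ be the component of $\Sigma(p)$ containing $(\ell_0,Z_0)$. Since $F_p$ is connected, the lifts of all its lines pass through the point $\widehat p$ of $\widehat\ell_0$ over $p$. As $p$ tends to $x$, the point $\widehat p$ tends to $e_0$ in $\widetilde Y$. Let $F$ be the flat limit of the curves $F_p$. Its lines pass through $x$, so $F$ is a projective curve in $\sH_3$. It contains $(\ell_0,Z_0)$.

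We claim that every $(\ell,Z)\in F$ satisfies $\varepsilon(\ell,Z)=0$ or $\varepsilon(\ell,Z)\ge3$. Choose an arc $(\ell_t,Z_t)\in F_{p(t)}$ tending to $(\ell,Z)$, with $p(t)\to x$, such that $X\cap\ell_t=Z_t$ for $t\ne0$. Let $M$ be the smooth surface which is the total space of the lines $\ell_t$ over a small disc. On $M$ we have $\sI_X\cdot\sO_M=\sO_M(-\sZ)\cdot\mathfrak a$, where $\mathfrak a$ has finitely many zeros, all on the central line $\ell$. Near $x\in\ell$ write $\mathfrak a=(g_1,g_2)$. A general linear combination $g$ of $g_1$ and $g_2$ vanishes on $\ell$ to order $\varepsilon=\varepsilon(\ell,Z)$ at $x$.

Suppose that $\varepsilon>0$. Resolve the rational map $M\dashrightarrow\widetilde Y$ by blowing up points. The exceptional set over $x$ is connected, and $(g_1:g_2)$ maps it onto $E_x$. Its image in $\widetilde Y$ is therefore a connected curve in $\widetilde f^{-1}(E_x)$. This curve contains $e_0$, as we see by following the section $p(t)$. Since $\widetilde f$ is \'etale at $e_0$, the only component of $\widetilde f^{-1}(E_x)$ through $e_0$ is $\Gamma$. So some exceptional curve maps onto $\Gamma$. By Lemma \ref{degree}, the strict transform of $\{g=0\}$ meets this exceptional curve in at least three points. The total transform of $\ell$ contains the exceptional curve, so $\varepsilon\ge3$. This proves the claim.

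By (a), only finitely many points of $F$ have $\varepsilon\ge3$. At all the others $\varepsilon=0$. At these points $x\in Z$, and the two sections of $L$ do not both vanish. Hence $F$ is supported in $T(x)$, and $L$ has nonnegative degree on each component of $F$.

Finally, restrict $\sO(-\sZ)$ to the section $p$ of the universal line over the family of curves $F_p$. The resulting line bundle is trivial on $F_p$ for $p\notin X$, and it equals $L$ on the components of $F$. Thus $L\cdot F=0$. It follows that $L$ has degree zero on every component of $F$, and in particular on one through $(\ell_0,Z_0)$.
\end{proof}

It remains to compare this inequality with the classical bounds for the genus of space curves.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that the triple curve of $X$ is reducible and that $X$ is not a Palatini scroll. Then $\Sigma$ is disconnected by Lemma \ref{components}. By Theorem \ref{known}(3) and Proposition \ref{mixed}(2), Condition \ref{big} holds and $d\ge7$.

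A general curve section of $X$ lies on no quadric, so Halphen's bound gives $\pi\le\frac16d(d-3)+1$ (see \cite{GP78}). Together with Proposition \ref{genus}, this yields $(d-6)(d-9)\le0$. It leaves only
$$(d,\pi)=(7,5),\quad(8,7),\quad(9,10).$$
In each case the curve section has maximal genus among the curves of its degree lying on no quadric. By \cite{GP78} it is the intersection of two cubics, or it is linked by two cubics to a plane curve. So it is arithmetically Cohen--Macaulay. Then the same holds for $X$, and $X$ lies on a cubic hypersurface. This cubic contains every $4$-secant line of $X$, which contradicts Proposition \ref{mixed}(1).
\end{proof}

\end{document}
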